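\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\eps{\varepsilon}
\newcommand\pa{\partial}
\newcommand\sH{\mathscr H}
\newcommand\cR{\mathcal R}
\newcommand\cL{\mathcal L}
\newcommand\cI{\mathcal I}
\newcommand\cB{\mathcal B}
\newcommand\cF{\mathcal F}
\newcommand\CI{\mathcal C^\infty}
\newcommand\bbR{\mathbb R}
\newcommand\bbC{\mathbb C}
\newcommand\bbZ{\mathbb Z}
\newcommand\bbS{\mathbb S}
\newcommand\ang[1]{\langle #1\rangle}
\newcommand\wt{\widetilde}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\CZ}{CZ}
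\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sfl}{sf}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tN}{N}
\renewcommand\Im{\operatorname{Im}}
\renewcommand\Re{\operatorname{Re}}

\begin{document}

\title[Reeb orbits and Rumin's signature operator]{Reeb orbits and the spectrum of Rumin's signature operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on every closed contact sub-Riemannian three-manifold, the positive eigenvalues of the signature operator of Rumin's complex satisfy a trace formula whose geometric side is a sum over closed Reeb orbits. In particular the spectrum generically determines the periods of the Reeb flow. We also prove that these eigenvalues come in asymptotic pairs, and that the parity of the pairing is a non-trivial homotopy invariant of the contact structure. The trace formula holds uniformly for the curl operators of metrics undergoing a sub-Riemannian limit.
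\end{abstract}

\maketitle

\section*{Introduction}

A sub-Riemannian metric on a contact three-manifold $M$ determines a flow on $M$ itself. If the contact distribution $\sH$ is oriented, there is exactly one contact form $\theta$ for which $d\theta$ restricts to the area form of the metric $g_{\sH}$, and hence a distinguished Reeb vector field $\cR$. We write $g_{\sH}=d\theta(\cdot,J\cdot)$, orient $M$ by $\theta\wedge d\theta$, and assume that $M$ is closed and connected. The metric also has a spectral theory, that of Rumin's complex \cite{Rumin:Formes},
\[
0\to\Omega^0_{\sH}M\xrightarrow{\ d_{\sH}\ }\Omega^1_{\sH}M\xrightarrow{\ D_{\sH}\ }\Omega^2_{\sH}M\xrightarrow{\ d_{\sH}\ }\Omega^3_{\sH}M\to0 .
\]
The signature operator of this complex is $S=*D_{\sH}$, acting on coclosed horizontal one-forms. It is self-adjoint and of second order, and its spectrum is discrete and unbounded in both directions.

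Rumin \cite{Rumin:Sub} showed that $S$ is what remains of the curl operator of the Riemannian metrics
\[
g_\eps=g_{\sH}\oplus\eps^{-2}\theta\otimes\theta
\]
in the sub-Riemannian limit $\eps\to0$. Albin and Quan \cite{AQ} constructed the heat kernels uniformly in this limit, in all dimensions. They deduced that the $\eta$-invariant and the analytic torsion of the Rumin complex differ from their Riemannian counterparts by local integrals, so that the relative invariants depend only on the topology of $M$. This leaves open whether the spectrum contains global information about the Reeb flow or the contact structure.

There are good reasons to expect that it does. Rumin and Seshadri \cite{RS} expressed their torsion function as a sum over Reeb orbits when the Reeb flow is a circle action preserving $J$; see also \cite{BHR,Rumin:Circle}. Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{CHT} found that the Reeb flow governs each Landau level of the scalar sub-Laplacian, which led to the conjecture that its periods are spectral invariants of that operator \cite{CHT:Spiral,CdV}. The difficulty is that infinitely many Landau levels, together with the region where the operator is elliptic, are superposed in a single sequence of eigenvalues. Our starting point is that for $S$ the sign of the eigenvalue undoes this superposition: the positive spectrum comes from one Landau level and its complex conjugate.

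Let $\gamma$ be a closed Reeb orbit, possibly multiply covered. We denote its period by $T_\gamma$, its primitive period by $T_\gamma^\#$, and its linearized return map on $\sH$ by $\Phi_\gamma$. The orbit is non-degenerate if $\det(\Id-\Phi_\gamma)\neq0$. A unitary trivialization of $\sH$ along $\gamma$ then defines the Conley--Zehnder index $\CZ(\gamma)$, and also the total angle $\vartheta(\gamma)$ through which Tanaka--Webster parallel transport rotates. A change of trivialization adds $2n$ to the first and $2\pi n$ to the second, so it does not affect
\[
a(\gamma)=\frac{T_\gamma^\#}{\pi}\,\frac{e^{-\frac i2(\pi\CZ(\gamma)+\vartheta(\gamma))}}{|\det(\Id-\Phi_\gamma)|^{1/2}} .
\]
Next let $X$ be a compact almost complex four-manifold with oriented boundary $M$ whose field of complex tangencies is $\sH$; one always exists \cite[\S4]{Gompf}. Set
\[
\iota(\sH)=\tfrac12\big(\chi(X)+\sign(X)+b_1(M)-1\big)\mod 2 .
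\]
This is the homotopy invariant of plane fields that underlies the mod two grading of monopole Floer homology \cite{KM}.

\begin{introthm}\label{thm:Main}
Let $0<\mu_1\le\mu_2\le\cdots$ be the positive eigenvalues of $S$.

i) The singular support of $\sum_je^{-it\mu_j}$ is contained in $\{0\}\cup\{\pm T_\gamma\}$. Let $\rho(\lambda)=\frac1{2\pi}\int e^{it\lambda}\hat\rho(t)\,dt$ with $\hat\rho\in\CI_c(0,\infty)$, and suppose that the orbits with period in the support of $\hat\rho$ are non-degenerate. Then
\begin{equation}\label{eq:Trace}
\sum_j\rho(\lambda-\mu_j)=\sum_\gamma a(\gamma)\,\hat\rho(T_\gamma)\,e^{i\lambda T_\gamma}+O(\lambda^{-1/2})\quad\text{as }\lambda\to\infty .
\end{equation}

ii) We have $\mu_{N+1}-\mu_N=O(N^{-\infty})$ along the integers $N\not\equiv\iota(\sH)$ mod $2$, and this fails along the integers $N\equiv\iota(\sH)$.

iii) Let $\mu_j(\eps)$ be the $j$-th positive eigenvalue of $\eps^{-1}{*_\eps}d$ on the one-forms of $(M,g_\eps)$, and let $\|A\|$ be the supremum of the operator norm of $\frac12\cL_{\cR}J$. Whenever $\mu_j(\eps)$ is less than $\eps^{-2}$, which is the eigenvalue of $\theta$,
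\begin{equation}\label{eq:Uniform}
0\le\mu_j-\mu_j(\eps)\le\frac{\eps^2\|A\|^2}{1-\eps^2\mu_j(\eps)} .
\end{equation}
Formula \eqref{eq:Trace} holds for the $\mu_j(\eps)$ with error $O(\lambda^{-1/2}+\eps^2\lambda)$, uniformly in $1\le\lambda\le\frac14\eps^{-2}$.
\end{introthm}

No symmetry of the metric and no embeddability of the CR structure is assumed. The first application is to the inverse spectral problem. Say that $\theta$ has simple periods if all of its closed orbits are non-degenerate and no two of them have the same period. This is a generic condition.

\begin{introcor}\label{cor:Periods}
The periods of the Reeb flow are exactly the positive singularities of $\sum_je^{-it\mu_j}$ in each of the following cases: for every $J$, if $\theta$ has simple periods; and for a residual set of $J$, if all closed orbits of $\theta$ are non-degenerate. In the first case the spectrum also determines the eigenvalues of each $\Phi_\gamma$.

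If $(\theta_s,J_s)$ is a smooth isospectral family, and each $\theta_s$ has simple periods and an Anosov Reeb flow, then $\psi_s^*\theta_s=\theta_0$ for an isotopy $\psi_s$.
\end{introcor}

The second application contrasts with the results of \cite{AQ}. The parity in part (ii) is a spectral invariant that is independent of the metric and of the contact form, but is not an invariant of $M$ alone.

\begin{introcor}\label{cor:Parity}
The spectrum of $S$ determines $\iota(\sH)$. Every closed connected oriented three-manifold carries two positive contact structures whose signature operators are not isospectral for any choice of sub-Riemannian metrics.
\end{introcor}

We do not settle the conjecture for the scalar sub-Laplacian; the results concern $S$. They are also specific to dimension three, since in higher dimensions the classical principal symbol of the signature operator takes both signs.

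\medskip
{\bf Further context.}
The model for \eqref{eq:Trace} is the formula of Duistermaat and Guillemin \cite{DG}. Its analogue for the contact sub-Laplacian, due to Melrose \cite{Melrose}, involves closed sub-Riemannian geodesics. Reeb orbits appear in the trace formula of Boutet de Monvel and Guillemin for Toeplitz operators \cite{BdMG}, and in that of Savale for a semiclassical family of magnetic Dirac operators \cite{Savale}. For K-contact forms, Bellini \cite{Bellini} recovers invariants of the form from heat coefficients.

We will show that the positive part of $S$ consists of two conjugate Toeplitz operators. From that point on, part (i) is in the spirit of \cite{BdMG}. We give a direct proof in order to identify the phase, using Zelditch's form of a quantized contact transformation \cite{Zelditch}, the Hermite ideal of Epstein and Melrose \cite{EM}, and Kato's adiabatic transport \cite{Kato}. When $\cL_\cR J=0$, the link between eigenforms of $S$ or of curl and holomorphic forms is known \cite{BHR,RS,PS}. The proof of (ii) uses the sub-Riemannian limit to pass to the Atiyah--Patodi--Singer theorem, along with a device familiar from gauge theory: a sign is computed as the spectral flow to a complex linear operator.

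\tableofcontents

\section{Rumin's complex in dimension three}\label{sec:Complex}

All $L^2$ norms are taken with respect to $\theta\wedge d\theta$. A one-form is horizontal if it annihilates $\cR$. We let $J$ act on horizontal one-forms through the metric, so that $\alpha\wedge\beta=\ang{J\alpha,\beta}\,d\theta$. Define $d_H$ and the horizontal curl $c$ by
\[
df=d_Hf+(\cR f)\theta,\qquad d\alpha=(c\alpha)\,d\theta+\theta\wedge\cL_\cR\alpha .
\]
Let $\delta_H$ be the adjoint of $d_H$ and $\Delta_H=\delta_Hd_H$. Stokes' theorem and $d^2=0$ give
\begin{equation}\label{eq:Identities}
c=\delta_HJ,\qquad c^*=-Jd_H,\qquad c\,\cL_\cR=\cR\,c .
\end{equation}

The Reeb flow preserves the pairing $\int\theta\wedge\alpha\wedge\beta$, so $J\cL_\cR$ is symmetric. Split it into the parts that commute and anticommute with $J$,
\[
J\cL_\cR=J\nabla_\cR+A .
\]
Here $\nabla_\cR$ is a metric covariant derivative commuting with $J$, namely that of the Tanaka--Webster connection, and $A=-\frac12[\cL_\cR,J]$ is a symmetric bundle endomorphism. Since $\delta_H=-cJ$ and $J\cL_\cR=\cL_\cR J+2A$, we get from \eqref{eq:Identities}
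\begin{equation}\label{eq:Commutator}
\delta_H\cL_\cR=\cR\,\delta_H-2cA .
\end{equation}

Rumin's middle differential is $D_\sH\alpha=d(\alpha-(c\alpha)\theta)=\theta\wedge(\cL_\cR\alpha+d_Hc\alpha)$, and $*(\theta\wedge\beta)=J\beta$. Thus
\[
S=J\cL_\cR-c^*c,\qquad Sd_H=0,\qquad\delta_HS=0 .
\]
It is convenient to remove the constraint $\delta_H\alpha=0$ by working with
\begin{equation}\label{eq:P}
P=S-d_H\delta_H=J\nabla_\cR+A-\Box,\qquad\Box=c^*c+d_H\delta_H .
\end{equation}
Its square is the Laplacian of the Rumin complex on one-forms. By \cite{Rumin:Formes} it is subelliptic, it has discrete spectrum, and $\dim\ker P=b_1(M)$. The operator $P$ equals $S$ on $\ker\delta_H$ and is negative on the orthogonal complement, so the $\mu_j$ are the positive eigenvalues of $P$. Finally $c^*c=J^{-1}d_H\delta_HJ$, so $\Box$ and $P-A$ commute with $J$.

\section{The sub-Riemannian limit}\label{sec:Limit}

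\subsection{The vertical component of an eigenform}
Write a one-form as $\alpha+g\theta$ with $\alpha$ horizontal. Its square norm for $g_\eps$ is $\|\alpha\|^2+\eps^2\|g\|^2$, and
\[
\eps^{-1}{*_\eps}d(\alpha+g\theta)=J\cL_\cR\alpha+c^*g+\eps^{-2}(c\alpha+g)\theta .
\]
It is therefore a coclosed eigenform with eigenvalue $\mu$ if and only if
\begin{equation}\label{eq:System}
J\cL_\cR\alpha+c^*g=\mu\alpha,\qquad c\alpha=-(1-\eps^2\mu)g,\qquad\delta_H\alpha=\eps^2\cR g .
\end{equation}
At $\eps=0$ this is the eigenvalue equation for $S$.

\begin{lemma}\label{lem:Scalar}
For $\eps\ge0$, a smooth real solution of \eqref{eq:System} satisfies
\begin{equation}\label{eq:Scalar}
\big(\Delta_H-\eps^2\cR^2+\mu(1-\eps^2\mu)\big)g=-2cA\alpha,
\end{equation}
and hence
\begin{equation}\label{eq:Energy}
\|d_Hg\|^2+\eps^2\|\cR g\|^2+\mu(1-\eps^2\mu)\|g\|^2\le2\|A\|\,\|\alpha\|\,\|d_Hg\| .
\end{equation}
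\end{lemma}

\begin{proof}
The first equation in \eqref{eq:System} says that $\cL_\cR\alpha-d_Hg=-\mu J\alpha$. Applying $\delta_H$ and using \eqref{eq:Commutator} gives $\cR\delta_H\alpha-2cA\alpha-\Delta_Hg=-\mu c\alpha$. The other two equations turn this into \eqref{eq:Scalar}. Now pair with $g$.
\end{proof}

The operator in \eqref{eq:Scalar} is positive when $0<\mu<\eps^{-2}$. This is the source of the difference between the two halves of the spectrum.

\subsection{Convergence of resolvents}
Let $\cB_\eps(a,f)=(*_\eps da+df,\delta_\eps a)$ be the odd signature operator of $g_\eps$ on $\Omega^1M\oplus\Omega^0M$, and let $T_\eps$ be $\eps^{-1}\cB_\eps$ plus $\eps^{-2}$ times the projection onto $\Omega^0M$. Write $(a,f)=(\alpha+u_1\theta/\eps,u_2)$, and set
\[
Z\alpha=(c\alpha,\delta_H\alpha),\qquad I(u_1,u_2)=(-u_2,u_1).
\]
Then $Z^*Z=\Box$, $ZJ=IZ$, and on the fixed Hilbert space of pairs $(\alpha,u)$ we have
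\begin{equation}\label{eq:T}
T_\eps=\begin{pmatrix}J\nabla_\cR+A&\eps^{-1}Z^*\\ \eps^{-1}Z&\eps^{-2}-I\cR\end{pmatrix}.
\end{equation}

By the Hodge decomposition $T_\eps$ has an orthogonal basis of eigenvectors of three kinds. The first are the vectors $(\alpha,\eps g,0)$ that solve \eqref{eq:System}. The second are
\begin{equation}\label{eq:Exact}
(d_Hf,\ \eps\cR f,\ \eps\nu f),\quad\text{where }(\Delta_H-\eps^2\cR^2)f=\ell f,\quad\ell=-\nu(1-\eps^2\nu)>0,
\end{equation}
with eigenvalue $\nu\notin[0,\eps^{-2}]$. The third is the constant function, with eigenvalue $\eps^{-2}$. So $\dim\ker T_\eps=b_1(M)$, and the eigenvalues of $T_\eps$ in $(0,\eps^{-2})$ are the $\mu_j(\eps)$ in that interval. The following is a variant of Rumin's convergence theorem \cite{Rumin:Sub}.

\begin{proposition}\label{prop:Resolvent}
For $z\notin\bbR$, $(T_\eps-z)^{-1}\to(P-z)^{-1}\oplus0$ in norm as $\eps\to0$. In particular $\mu_j(\eps)\to\mu_j$ for each $j$.
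\end{proposition}

\begin{proof}
For smooth $\alpha$ we have $T_\eps(\alpha,-\eps Z\alpha)=(P\alpha,O(\eps))$. Hence the resolvents converge on every vector of the form $(\beta,0)$.

Next consider a sequence of normalized basis eigenvectors with bounded eigenvalues and $\eps\to0$. We claim that a subsequence converges to a vector of the form $(\alpha,0)$. For the first kind, \eqref{eq:System} gives $(1-\eps^2\mu)\|g\|^2=-\ang{\alpha,c^*g}\le\|d_Hg\|$. Together with \eqref{eq:Energy} this bounds $d_Hg$, $\eps\cR g$ and $g$ in $L^2$. Then \eqref{eq:System} bounds $(\cL_\cR\alpha,c\alpha,\delta_H\alpha)$. This operator has injective symbol, so $\alpha$ is bounded in the Sobolev space $H^1$, while $\eps g\to0$.

For the second kind take $\|f\|=1$ in \eqref{eq:Exact}. The numbers $\ell$ are bounded, and bounded below by the first positive eigenvalue of $\Delta_H$. By subellipticity we may assume that $\ell\to\ell_0$, that $f\to f_0$ in $L^2$, and that $d_Hf\to d_Hf_0$ weakly. Then $\Delta_Hf_0=\ell_0f_0$, so $\|d_Hf\|^2+\eps^2\|\cR f\|^2=\ell\to\|d_Hf_0\|^2$. Thus $d_Hf$ converges strongly and $\eps\cR f\to0$, which proves the claim.

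Orthonormal subsets of a precompact set have bounded cardinality, so the number of eigenvalues of $T_\eps$ in a fixed interval stays bounded as $\eps\to0$. Let $Q_n$ be finite rank orthogonal projections increasing to the projection onto the first summand. The claim now gives $\lim_n\limsup_{\eps\to0}\|(\Id-Q_n)(T_\eps-z)^{-1}\|=0$. On the other hand $Q_n(T_\eps-z)^{-1}$ converges in norm, by the first paragraph applied to $\bar z$. This proves the convergence of the resolvents. The last assertion follows because $T_\eps$ and $P$ have kernels of equal dimension.
\end{proof}

\subsection{Uniform convergence of the positive eigenvalues}\label{sec:Uniform}
Put $s=\eps^2$. The $\mu_j(\eps)$ are eigenvalues of the fixed quadratic form $\int a\wedge da$ with respect to the norm $\|\alpha\|^2+s\|g\|^2$. By analytic perturbation theory \cite[Chapter VII]{Kato} they are continuous and piecewise analytic for $s>0$, with
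\[
\frac{d\mu}{ds}=-\frac{\mu\|g\|^2}{\|\alpha\|^2+s\|g\|^2}
\]
for a corresponding eigenform. Thus $\mu$ is non-increasing and $s\mu$ is non-decreasing in $s$. The right side of \eqref{eq:Energy} is at most $\|d_Hg\|^2+\|A\|^2\|\alpha\|^2$, so $\mu(1-s\mu)\|g\|^2\le\|A\|^2\|\alpha\|^2$. If $\eps^2\mu_j(\eps)<1$ it follows that
\[
0\le-\frac{d\mu}{ds}\le\frac{\|A\|^2}{1-s\mu}\le\frac{\|A\|^2}{1-\eps^2\mu_j(\eps)}\qquad\text{for }0<s\le\eps^2 .
\]
Integrating and using Proposition \ref{prop:Resolvent} proves \eqref{eq:Uniform}.

\section{Interlude: the Heisenberg calculus}\label{sec:Calculus}

We collect the facts that we need; see \cite{BG,Taylor,Ponge} for details. Write the Heisenberg group as $\bbC\times\bbR$ with
\[
(w,z)(w',z')=\big(w+w',\,z+z'-\tfrac12\omega(w,w')\big),\qquad\omega(w,w')=\Im(\bar ww').
\]
A Darboux chart is one in which $\theta$ is the left-invariant form $dz+\frac12\omega(w,dw)$. In such a chart $\cR=\pa_z$.

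An operator $Y$ belongs to $\Psi^m$ if its kernel is smooth off the diagonal and in Darboux charts has the form $k(y,y^{-1}x)$, where the Fourier transform of $k(y,\cdot)$ is a symbol $a(y,\eta,\sigma)\sim\sum_{n\ge0}a_n$, with $a_n$ homogeneous of degree $m-n$ under $(\eta,\sigma)\mapsto(r\eta,r^2\sigma)$. These operators form a filtered $*$-algebra, invariant under contactomorphisms, in which asymptotic sums exist, also with smooth parameters. They are microlocal, bounded on $L^2$ if $m\le0$, and compact if $m<0$. Horizontal derivatives have order one and $\cR$ has order two. We write $\equiv$ for equality modulo smoothing operators.

The leading term of $Y$ at a point is a left-invariant operator on the group. Letting it act on functions $e^{iz}v(w)$ with $v$ Schwartz gives an operator $\tN(Y)$ acting on $v$. The map $\tN$ respects products and adjoints. A differential operator is Rockland if its leading terms are injective on the smooth vectors of all non-trivial irreducible unitary representations. If $\Delta\ge0$ is a self-adjoint Rockland differential operator of order $m$, then $\Delta^{-s}$, defined to vanish on $\ker\Delta$, belongs to $\Psi^{-ms}$ \cite[\S5.3]{Ponge}, \cite[Theorem 2]{DH}.

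Let $\Sigma^\pm\subseteq T^*M$ be the cones of positive and negative multiples of $\theta$, and $\Sigma=\Sigma^+\cup\Sigma^-$. We say that $Y$ is supported on a cone if $QY\equiv0$ for every classical pseudodifferential operator $Q$ whose microsupport misses that cone. Let $\cI^m$ consist of the elements of $\Psi^m$ supported on $\Sigma^+$. These form an ideal, the Hermite ideal of \cite{EM}.

\begin{lemma}\label{lem:Hermite}
An element of $\Psi^m$ supported on $\Sigma$ is a sum of elements of $\Psi^m$ supported on $\Sigma^+$ and on $\Sigma^-$, uniquely modulo smoothing operators. In a Darboux chart the kernel of $Y\in\cI^m$ is, up to a smooth function,
\begin{equation}\label{eq:Hermite}
\frac1{2\pi}\int_0^\infty e^{i\sigma z}\,b(y,\sqrt\sigma\,w,\sigma)\,\sigma\,d\sigma,\qquad(w,z)=y^{-1}x,
\end{equation}
where $b\sim\sum_{n\ge0}\sigma^{(m-n)/2}b^{(n)}(y,w)$ in the Schwartz functions of $w$.
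\end{lemma}

\begin{proof}
For $\eta\ne0$ and $s\in\bbR$, the function $a(y,r\eta,rs)$ decays rapidly as $r\to\infty$. Its expansion is $\sum_{n,l}r^{m-n-l}s^l\pa_\sigma^la_n(y,\eta,0)/l!$. Hence every $a_n$ vanishes to infinite order at $\sigma=0$, or equivalently $a_n(y,\cdot,\pm1)$ is Schwartz. Sum the parts with $\sigma>0$ and $\sigma<0$ separately, and invert the Fourier transform in $\eta$. Uniqueness holds because an operator supported on both $\Sigma^+$ and $\Sigma^-$ is smoothing.
\end{proof}

We call $b^{(0)}$ the symbol of $Y\in\cI^m$. It is related to $\tN(Y)$ by
\begin{equation}\label{eq:Twisted}
\tN(Y)v(w)=\int b^{(0)}(w-w')\,e^{\frac i2\omega(w',w)}v(w')\,dw' .
\end{equation}
So $\tN(Y)$ vanishes identically if and only if $Y\in\cI^{m-1}$, and the symbol of $Y'Y$ is $\tN(Y')b^{(0)}$.

\section{The wave kernel of the positive spectrum}\label{sec:Wave}

\subsection{The positive spectral projection}
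Let $K$ and $\bar K$ be the subbundles of the complexified horizontal one-forms on which $J=-i$ and $J=i$. At a given point choose the Darboux chart so that $J$ acts on $w$ as multiplication by $i$. The left-invariant orthonormal frame satisfies $[e_1,e_2]=-\cR$, and on the group
\[
\Box=-(e_1+Je_2)(e_1-Je_2)=\Delta_H-J\cR .
\]
So the leading term of $P$ is $-\Delta_H+2J\cR$. The operator $\tN(\Delta_H)$ is the Landau Hamiltonian, with eigenvalues $1,3,5,\dots$. Its lowest eigenspace is
\[
\cF=\{f(w)e^{-|w|^2/4}\in L^2(\bbC):f\text{ holomorphic}\},
\]
and the projection onto $\cF$ is \eqref{eq:Twisted} with $b^{(0)}=\frac1{2\pi}e^{-|w|^2/4}$. Therefore the eigenvalues of $\tN(P)$ are
\begin{equation}\label{eq:Levels}
1,-1,-3,\dots\ \text{ on }K,\qquad-3,-5,-7,\dots\ \text{ on }\bar K .
\end{equation}
The same holds at negative frequencies, by conjugation. The classical principal symbol of $P$ is minus the square norm of the horizontal part of the covector. Thus $P$ and $P^2$ are Rockland.

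Let $\Pi$ be the orthogonal projection onto the positive eigenspaces of $P$.

\begin{lemma}\label{lem:Projection}
There is a self-adjoint $\Pi^+\in\cI^0$ with
\[
\Pi\equiv\Pi^++\overline{\Pi^+},\qquad(\Pi^+)^2\equiv\Pi^+,\qquad[P,\Pi^+]\equiv0,
\]
such that $\tN(\Pi^+)$ is the projection onto $\cF\otimes K$.
\end{lemma}

\begin{proof}
We have $\Pi\equiv\frac12(\Id+P|P|^{-1})\in\Psi^0$. The operator $\tN(|P|^{-1})=\tN(|P|^{-1/2})^2$ is non-negative and has square $\tN(P)^{-2}$. Hence $\tN(\Pi)$ is the positive spectral projection of $\tN(P)$, and by \eqref{eq:Levels} its range is $\cF\otimes K$.

We claim that $\Pi$ is supported on $\Sigma$. Let $\alpha$ be a normalized eigenform with eigenvalue $\mu>0$. Any smoothing operator applied to $\alpha=\mu^{-n}P^n\alpha$ gives $O(\mu^{-\infty})$. Let $Q,Q'$ be classical operators of order zero with scalar principal symbols and microsupport disjoint from $\Sigma$, with $Q'$ microlocally the identity near the microsupport of $Q$. Pair the equation $(\mu-P)Q\alpha=-[P,Q]\alpha$ with $Q\alpha$. As $-P$ is elliptic and positive away from $\Sigma$, G{\aa}rding's inequality gives
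\[
\mu\|Q\alpha\|^2+C^{-1}\|Q\alpha\|_{H^1}^2\le C\|Q\alpha\|^2+C\|Q'\alpha\|\,\|Q\alpha\|_{H^1}+O(\mu^{-\infty}).
\]
So $\|Q\alpha\|\le C\mu^{-1/2}\|Q'\alpha\|+O(\mu^{-\infty})$, and by iteration $\|Q\alpha\|=O(\mu^{-\infty})$. By subellipticity, the number of eigenvalues below $\mu$ and each Sobolev norm of $\alpha$ grow polynomially. Interpolation then shows that $Q\Pi$ is smoothing.

Now split $\Pi$ using Lemma \ref{lem:Hermite}. The remaining assertions follow from the uniqueness of the splitting, because $\Pi$ is a real self-adjoint projection commuting with $P$.
\end{proof}

The next result identifies $P\Pi^+$ with the Toeplitz operator of the Reeb field, four orders beyond the leading one.

\begin{proposition}\label{prop:Toeplitz}
With $E=P+i\nabla_\cR$ we have $\Pi^+E\,\Pi^+\in\cI^{-2}$.
\end{proposition}

\begin{proof}
Suppose that $Y\in\cI^m$ satisfies $Y\equiv Y\Pi^+$, and that $LY+YP\in\Psi^{m+1}$ for some $L\in\Psi^2$ with $\tN(L)\ge0$. Since $\tN(\Pi^+P)=\tN(\Pi^+)$, we get $(\tN(L)+1)\tN(Y)=0$, and so $Y\in\cI^{m-1}$. We apply this observation to two operators.

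First, \eqref{eq:Scalar} at $\eps=0$ says that $\Delta_H\,c\Pi+c\Pi P=2cA\Pi$. The same identity holds for $\Pi^+$ modulo smoothing operators, and its right side has order one. Starting from $c\Pi^+\in\cI^1$, two applications give $c\Pi^+\in\cI^{-1}$. Also $\delta_H\Pi=0$, so $\delta_H\Pi^+\equiv0$.

Second, let $Y=p_{\bar K}\Pi^+$, where $p_{\bar K}$ projects onto $\bar K$, and let $L$ be the restriction of $A-P$ to sections of $\bar K$. Then $\tN(L)>0$ by \eqref{eq:Levels}, and $LY+YP\equiv p_{\bar K}A\Pi^+$ has order zero. Two applications give $Y\in\cI^{-2}$.

By \eqref{eq:P} we have $E=2ip_{\bar K}\nabla_\cR+A-\Box$. Hence
\[
\Pi^+E\,\Pi^+\equiv2i\,Y^*\nabla_\cR Y+\Pi^+A\Pi^+-(c\Pi^+)^*(c\Pi^+).
\]
The first and last terms have order $-2$. So does the middle one, because $A$ exchanges $K$ and $\bar K$.
\end{proof}

\subsection{The model problem}\label{sec:Model}
Let $\phi_t$ be the Reeb flow and $\tau_t$ the parallel transport of $\nabla_\cR$. Define $V_t=e^{-t\nabla_\cR}$ by $(V_t\alpha)(\phi_tx)=\tau_t\alpha(x)$, and put
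\[
\Pi_t=V_t^{-1}\Pi^+V_t,\qquad E_t=V_t^{-1}EV_t .
\]
The family $\Pi_t$ is smooth in $\cI^0$, since in a Darboux chart $\phi_t$ is a central translation and only moves the variable $y$ in \eqref{eq:Hermite}. Likewise $\Pi_tE_t\Pi_t$ is smooth in $\cI^{-2}$.

Fix $x\in M$, identify $\sH_x$ unitarily with $\bbC$, and write
\[
\zeta=\tau_t^{-1}d\phi_t(w)=p\,w+q\,\bar w,\qquad|p|^2-|q|^2=1,\qquad m=q/p .
\]
As $\cL_\cR-\nabla_\cR$ anticommutes with $J$, we have $\dot\zeta=\kappa\bar\zeta$ for some $\kappa(t)\in\bbC$. That is, $\dot p=\kappa\bar q$ and $\dot q=\kappa\bar p$. So $\dot m=\kappa/p^2$ and
\begin{equation}\label{eq:Berry}
\frac{\dot p}p=\frac{\bar m\,\dot m}{1-|m|^2}.
\end{equation}
The range of $\tN(\Pi_t)$ is $\cF_t\otimes K$, where $\cF_t$ consists of the $L^2$ functions $f(\zeta)e^{-|\zeta|^2/4}$ with $f$ holomorphic. Using the continuous square root with $p(0)^{1/2}=1$, define
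\[
b_t(w)=\frac1{2\pi p^{1/2}}\exp\Big(-\frac14\big(|w|^2+m\bar w^2\big)\Big).
\]
We regard $b_t$ as a symbol acting on $K$ and vanishing on $\bar K$.

\begin{lemma}\label{lem:Model}
The symbols that are fixed by composition with $\tN(\Pi_t)$ on the left and $\tN(\Pi_0)$ on the right are the multiples of $b_t$. Moreover $\tN(\Pi_t)\dot b_t=0$.
\end{lemma}

\begin{proof}
Expanding the exponents shows that
\begin{equation}\label{eq:Bargmann}
b_t(w-w')e^{\frac i2\omega(w',w)}=\frac1{2\pi p^{1/2}}\exp\Big(\frac{\bar q\zeta^2+2\zeta\bar w'-q\bar w'^2}{4p}-\frac{|\zeta|^2+|w'|^2}4\Big).
\end{equation}
So $b_t$ is fixed by both projections. Any such symbol defines an intertwiner from $\cF$ to $\cF_t$ for the left action of the Heisenberg group. These representations are irreducible, so the first claim follows from Schur's lemma.

In particular the orthogonal projection of $\dot b_t$ onto $\cF_t$ is a multiple of $b_t$, and it suffices to show that $\ang{\dot b_t,b_t}=0$. Differentiating
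\[
\int\exp\big(-\tfrac12|w|^2-\tfrac14m\bar w^2-\tfrac14\bar mw^2\big)\,dw=2\pi(1-|m|^2)^{-1/2}
\]
with respect to $m$, we find
\[
\frac{\ang{\dot b_t,b_t}}{\|b_t\|^2}=-\frac{\dot p}{2p}+\frac{\bar m\,\dot m}{2(1-|m|^2)} .
\]
This vanishes by \eqref{eq:Berry}.
\end{proof}

\subsection{Asymptotically solving the wave equation}

\begin{theorem}\label{thm:Wave}
There is a smooth family $B(t)\in\cI^0$, $t\in\bbR$, with symbol $b_t$, such that the kernel of $e^{-itP}\Pi^+-V_tB(t)$ is smooth on $\bbR\times M^2$.
\end{theorem}

\begin{proof}
Let $\mathcal M^n$ be the space of smooth families $B\in\cI^{-n}$ with $B\equiv\Pi_tB\Pi_0$. By Lemma \ref{lem:Model} their symbols are of the form $f(t,x)b_t$. Every smooth $f$ occurs, since we may quantize $fb_t$ and compose with the two projections. The operator
\[
\mathcal TB=\Pi_t\dot B+i\,\Pi_tE_t\Pi_tB
\]
maps $\mathcal M^n$ to itself. By Proposition \ref{prop:Toeplitz} and Lemma \ref{lem:Model} it acts on symbols by $fb_t\mapsto\dot fb_t$.

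Choose $B_0\in\mathcal M^0$ with symbol $b_t$. Then $\mathcal TB_0\in\mathcal M^1$ and $B_0(0)-\Pi^+\in\cI^{-1}$. Once both errors have order $-n$, we remove their symbols by adding an element of $\mathcal M^n$, because this only prescribes $\dot f$ and $f(0)$. An asymptotic sum gives $B\in\mathcal M^0$ with $\mathcal TB\equiv0$ and $B(0)\equiv\Pi^+$.

Let $U=V_tB$. Then $\Pi^+U\equiv U$, and since $[P,\Pi^+]\equiv0$,
\[
(\pa_t+iP)U\equiv\Pi^+(\pa_t+iP)U\equiv V_t\,\mathcal TB\equiv0 .
\]
The group $e^{-itP}$ acts smoothly on the smooth sections, which are the intersection of the domains of the powers of $P$. Duhamel's formula finishes the proof.
\end{proof}

\subsection{Trace of the wave kernel}\label{sec:Trace}
Set
\begin{equation}\label{eq:F}
F=\Pi\big(\Pi^+-\overline{\Pi^+}\big)\Pi .
\end{equation}
This operator is self-adjoint and purely imaginary, so its diagonal entries in a real eigenbasis vanish. Since $\Pi+F\equiv2\Pi^+$, Theorem \ref{thm:Wave} gives, for any $\hat\rho\in\CI_c(\bbR)$,
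\begin{equation}\label{eq:TraceIntegral}
\sum_j\rho(\lambda-\mu_j)=\frac1\pi\int_\bbR\int_M\hat\rho(t)e^{it\lambda}\tr\big(\tau_tB(t;x,\phi_tx)\big)\,dx\,dt+O(|\lambda|^{-\infty}).
\end{equation}
The restriction of the kernel is well defined because the phase in \eqref{eq:Hermite} has $t$-derivative $-\sigma$. The integrand is smooth where $\phi_tx\ne x$, which proves the statement about the singular support in Theorem \ref{thm:Main}.

Near $t=0$ we have $(\phi_tx)^{-1}x=(0,-t)$ and $b_0(0)=\frac1{2\pi}$. So if $\hat\rho$ is supported near zero, then \eqref{eq:TraceIntegral} equals $\hat\rho(0)\vol(M)\lambda/2\pi^2+O(\lambda^{1/2})$. Taking $\rho\ge0$ gives, in the usual way,
\begin{equation}\label{eq:Weyl}
\#\{j:|\mu_j-\lambda|\le1\}=O(\lambda),\qquad\#\{j:\mu_j\le\lambda\}\sim\frac{\vol(M)}{4\pi^2}\lambda^2 .
\end{equation}

Now assume the hypotheses of \eqref{eq:Trace}. Non-degenerate orbits are isolated, so only finitely many contribute. Let $\gamma$ be one of them and $T$ its period. In a Darboux chart centered on a point of $\gamma$, for $t$ near $T$,
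\[
\phi_t(w,z)=\big(\Phi(w),\,z+G(w)+t-T\big),\qquad\Phi(w)=\Phi_\gamma w+O(|w|^2).
\]
As $\phi_T$ preserves $\theta$, we have $dG=\frac12\omega(w,dw)-\frac12\omega(\Phi,d\Phi)$, and so $G=O(|w|^3)$. By the group law,
\[
(\phi_tx)^{-1}x=\big(w-\Phi(w),\ T-t-G(w)+\tfrac12\omega(\Phi(w),w)\big).
\]
Localize the $x$-integral in \eqref{eq:TraceIntegral} with a cut-off $\chi(w,z)$ of small support, insert \eqref{eq:Hermite}, and replace $w$ by $w/\sqrt\sigma$. The result has the form
\[
\frac1{2\pi}\int_0^\infty e^{-i\sigma(t-T)}h(t,\sigma)\,d\sigma .
\]
Non-degeneracy gives $|w-\Phi(w)|\ge C^{-1}|w|$, so the rescaled integrand decays rapidly in $w$, uniformly in $\sigma$. By Taylor's theorem $h(t,\sigma)=h_0(t)+O(\sigma^{-1/2})$, together with all $t$-derivatives, and
\[
h_0(T)=\int\chi(0,z)\,e^{-i\vartheta(\gamma)}\,\Gamma\,dz,\qquad\Gamma=\int b_T(w-\Phi_\gamma w)\,e^{\frac i2\omega(\Phi_\gamma w,w)}\,dw .
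\]
Here $e^{-i\vartheta(\gamma)}$ is the action of $\tau_T=e^{\vartheta(\gamma)J}$ on $K$. The $t$-integral in \eqref{eq:TraceIntegral} decays rapidly in $\lambda-\sigma$, so this piece contributes
\begin{equation}\label{eq:Piece}
\tfrac1\pi\,\hat\rho(T)e^{i\lambda T}h_0(T)+O(\lambda^{-1/2}).
\end{equation}

It remains to compute $\Gamma$. In the chosen trivialization along $\gamma$, parallel transport is a rotation $e^{i\vartheta_t}$ and the linearized flow is $w\mapsto\wt pw+\wt q\bar w$, where $(\wt p,\wt q)=e^{i\vartheta_t}(p,q)$. Let $\psi$ be the value at $t=T$ of the continuous argument of $\wt p$. The exponent in \eqref{eq:Bargmann} is unchanged if $(p,q,\zeta)$ is multiplied by $e^{i\vartheta_T}$. So we may put $\zeta=w'=\Phi_\gamma w$ and obtain
\[
\Gamma=\frac1{2\pi p^{1/2}}\int\exp\Big(\frac{\overline{\wt q}\,\zeta^2-\wt q\,\bar\zeta^2}{4\wt p}-\frac{\wt p-1}{2\wt p}|\zeta|^2\Big)\,d\zeta
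=p^{-1/2}\Big(\frac{\wt p}{\tr\Phi_\gamma-2}\Big)^{1/2},
\]
using $(\wt p-1)^2+|\wt q|^2=\wt p\,(\tr\Phi_\gamma-2)$. The last square root is the principal one, because a convergent Gaussian integral over $\bbR^2$ has positive real part.

The index $\CZ(\gamma)$ is the unique integer $k$ such that $|\psi-\pi k|<\pi$ and $(-1)^k$ is the sign of $\tr\Phi_\gamma-2$. Indeed, $\tr\Phi_\gamma=2\Re\wt p$ and $|\wt p|\ge1$, so this integer exists and is locally constant on non-degenerate paths, and it has the right value on the elliptic and hyperbolic normal forms. Since $\arg p=\psi-\vartheta(\gamma)$ and $\det(\Id-\Phi_\gamma)=2-\tr\Phi_\gamma$, we conclude that
\[
\Gamma=e^{\frac i2(\vartheta(\gamma)-\pi\CZ(\gamma))}\,|\det(\Id-\Phi_\gamma)|^{-1/2}.
\]
This does not depend on the point of $\gamma$. Summing \eqref{eq:Piece} over a partition of unity produces the factor $T_\gamma^\#$ and proves part (i) of Theorem \ref{thm:Main}.

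To finish part (iii), let $1\le\lambda\le\frac14\eps^{-2}$. If $\eps^2\mu_j(\eps)\le\frac12$, then \eqref{eq:Uniform} gives
\[
|\rho(\lambda-\mu_j(\eps))-\rho(\lambda-\mu_j)|\le C\eps^2(1+|\lambda-\mu_j|)^{-3},
\]
and these terms sum to $O(\eps^2\lambda)$ by \eqref{eq:Weyl}. For the other $j$ we have $\mu_j\ge\mu_j(\eps)>\frac12\eps^{-2}\ge2\lambda$ and $\mu_j(\eps)\ge\mu_j(1)$. Both values of $\rho$ are then at most $C\mu_j(\eps)^{-5}\le2C\eps^2\mu_j(1)^{-4}$, which is summable by the Riemannian Weyl law. This proves part (iii).

\begin{remark}
On $\bbS^3\subseteq\bbC^2$ take the Sasakian structure with Reeb flow $(e^{ia_1t}z_1,e^{ia_2t}z_2)$, with $a_1/a_2$ irrational. Here $A=0$, so \eqref{eq:Scalar} forces $c\alpha=\delta_H\alpha=0$ when $\mu>0$. The forms $\theta\wedge\alpha$ are thus real parts of holomorphic two-forms, and
\[
\sum_je^{-it\mu_j}=\frac2{(e^{ia_1t}-1)(e^{ia_2t}-1)} .
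\]
The residue at $T_\gamma$ is $a(\gamma)/i$, in agreement with \eqref{eq:Trace}.
\end{remark}

\section{The periods of the Reeb flow}

We now prove Corollary \ref{cor:Periods}. If all orbits are non-degenerate, the periods form a discrete set. By \eqref{eq:Trace}, the spectrum determines
\[
a(T)=\sum_{T_\gamma=T}a(\gamma),
\]
and $T$ is a singularity whenever $a(T)\ne0$.

If $\theta$ has simple periods, each sum has one term and so every period is a singularity. The primitive periods are those that are not proper multiples of other periods. Hence we know $T^\#_\gamma$, and then $|2-\tr\Phi_\gamma|$. The double cover gives $|2-\tr\Phi_\gamma^2|=|2-\tr\Phi_\gamma|\,|2+\tr\Phi_\gamma|$. Together these determine $\tr\Phi_\gamma$, and so the eigenvalues of $\Phi_\gamma$.

Next fix a non-degenerate $\theta$ and a period $T$. The set of $J$ with $a(T)\ne0$ is open, and by Baire's theorem it suffices to show that it is dense. The orbits of period $T$ have disjoint images, and $a(\gamma)$ depends on $J$ only through $\vartheta(\gamma)$, which is additive under iteration. So it is enough to change $\vartheta$ for one primitive orbit by an arbitrarily small perturbation of $J$ supported near that orbit. We keep $J$ fixed near a base point, so that $\psi$ is unchanged. By \eqref{eq:Berry},
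\[
\vartheta=\psi-\Im\int\frac{\bar m\,dm}{1-|m|^2},
\]
where $m(t)$ is the path in the unit disk that represents $d\phi_t^{-1}J\,d\phi_t$. Every small perturbation of this path on a short interval comes from a perturbation of $J$. The differential of the integrand is an area form, so a perturbation that encloses non-zero area changes $\vartheta$.

The last assertion follows by the argument of Guillemin and Kazhdan \cite{GK}. Each closed orbit persists in $s$, and its period lies in a fixed discrete set, so it is constant. The derivative of the period is $\int_\gamma\dot\theta_s$, which therefore vanishes. By the smooth Liv\v sic theorem with parameters \cite{LMM}, a smooth family of functions with vanishing integrals over the closed orbits of a smooth family of volume-preserving Anosov flows is a smooth family of coboundaries. Thus $\dot\theta_s(\cR_s)=\cR_su_s$. Let $Y_s$ be the horizontal field with $Y_s\lrcorner\,d\theta_s=du_s-\dot\theta_s$. The Lie derivative of $\theta_s$ along $Y_s-u_s\cR_s$ is $-\dot\theta_s$, so this field generates the required isotopy.

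\section{The parity of the spectrum}

In this section all vector spaces are real. A skew-adjoint Fredholm operator $Y$ has a mod two index $\ind_2Y=\dim\ker Y$ mod $2$, which is invariant under continuous deformations and compact skew-adjoint perturbations \cite{AS}. The spectral flow $\sfl$ of a path of self-adjoint operators is the net number of eigenvalues that pass from $(-\infty,0]$ to $(0,\infty)$.

\subsection{Pairing of eigenvalues}
The operator $iF$ from \eqref{eq:F} is real and skew-adjoint on the range of $\Pi$, and
\[
F^2\equiv\Pi,\qquad[P,F]\equiv0 .
\]
In particular it is Fredholm. Since $J=-i$ on $K$, Lemma \ref{lem:Projection} shows that $\Pi J\Pi+iF$ is compact. We define
\[
\iota_{\rm an}=\ind_2(iF)=\ind_2(\Pi J\Pi).
\]

\begin{proposition}\label{prop:Pairing}
Fix $n\geq 0$. If $N$ is large enough and $\mu_{N+1}-\mu_N\ge N^{-n}$, then $N\equiv\iota_{\rm an}$ mod $2$.
\end{proposition}

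\begin{proof}
In an orthonormal basis of positive eigenforms, the entries of a smoothing operator are $O((jk)^{-\infty})$, by \eqref{eq:Weyl}. This applies to $(\mu_j-\mu_k)F_{jk}$. The gap hypothesis then shows that the block of $F$ with $j\le N<k$ has norm $o(1)$ as $N\to\infty$. Since $F^2\equiv\Pi$, the block $F'$ with $j,k>N$ satisfies $(F')^2=\Id+o(1)$ and so is invertible. Now $iF$ is a finite rank perturbation of $0\oplus iF'$, whose kernel has dimension $N$.
\end{proof}

Thus $\mu_{N+1}-\mu_N=O(N^{-\infty})$ for $N\not\equiv\iota_{\rm an}$. This cannot also hold for the other parity, because $\mu_N\to\infty$. Part (ii) of Theorem \ref{thm:Main} therefore follows from the next result.

\subsection{The index formula}

\begin{theorem}\label{thm:Index}
$\iota_{\rm an}=\iota(\sH)$.
\end{theorem}

\begin{proof}
For $0\le s\le1$ define $P_s$ and $T_{\eps,s}$ by replacing $A$ with $sA$ in \eqref{eq:P} and \eqref{eq:T}. Then $P_0$ commutes with $J$ and $T_{\eps,0}$ commutes with $J\oplus I$, so their eigenvalues have even multiplicity. All congruences below are modulo two.

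\emph{Step 1: $\iota_{\rm an}\equiv\sfl(P_s)$.}
For $\nu$ outside the spectrum of $P_s$, let $\Pi_{s,\nu}$ be its spectral projection for $(\nu,\infty)$. Integrate the resolvent identity along the line $\Re z=\nu$. This shows that $\Pi_{s,\nu}$ is norm continuous in $s$ while $\nu$ stays outside the spectrum, and that all of these projections agree modulo compact operators. So the compression of $J$ to the range of $\Pi_{s,\nu}$ is Fredholm, with locally constant mod two index. That index is zero at $s=0$, and it changes by one each time a dimension is added to the range or removed from it.

\emph{Step 2: $\sfl(P_s)\equiv\sfl(T_{\eps,s})$ for small $\eps$.}
By Proposition \ref{prop:Resolvent} and a Neumann series at $|\Im z|>\|A\|$, the resolvents of $T_{\eps,s}$ converge in norm to those of $P_s$, uniformly in $s$. Choose $\nu>0$ outside the spectrum of $P_0$, such that $P_1$ has no non-zero eigenvalue in $[-\nu,\nu]$. Spectral flow is computed from finitely many eigenvalue counts in bounded intervals, so $\sfl(T_{\eps,s}-\nu)=\sfl(P_s-\nu)$ for small $\eps$. The kernels of $T_{\eps,1}$ and $P_1$ have equal dimension, so $T_{\eps,1}$ has no eigenvalue in $(0,\nu]$ either. At $s=0$ all multiplicities are even. Hence removing $\nu$ changes neither parity.

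\emph{Step 3: the spectral flow from $\eps^{-1}\cB_\eps$ to $T_{\eps,1}$ is $1$.}
Along the segment between them we add $r\in[0,\eps^{-2}]$ times the projection onto functions. Nothing changes on coclosed one-forms. On the span of a non-constant eigenfunction and its differential, the determinant is negative and independent of $r$. The constant function has eigenvalue $r$.

\emph{Step 4: the spectral flow from $T_{\eps,0}$ to $\eps^{-1}\cB_\eps$.}
After a homotopy, $X$ has a collar with outward coordinate $v$ on which its almost complex structure equals $J$ on $\sH$ and sends $\pa_v$ to $\eps\cR$. Choose a compatible metric equal to $dv^2+g_\eps$ there. Writing one-forms on the collar as $a-f\,dv$, the operator
\[
d^*+d^+:\Omega^1X\longrightarrow\Omega^0X\oplus\Omega^+X
\]
becomes $\pa_v+\cB_\eps$, up to a bundle isomorphism, and the almost complex structure becomes $J\oplus I$. The principal symbol of $d^*+d^+$ is complex linear on all of $X$, since it is identified with that of $\bar\pa^*+\bar\pa$ on $(0,1)$-forms.

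Let $T$ be a self-adjoint differential operator with the principal symbol of $\eps^{-1}\cB_\eps$. Denote by $i(T)$ the index of $d^*+d^+$ on the forms whose boundary values lie in the strictly positive spectral subspace of $T$. This index does not depend on lower order terms of the interior operator, and $i(T')-i(T)$ is the spectral flow from $T$ to $T'$ \cite{BW}. Replacing $d^*+d^+$ by its complex linear part shows that $i(T_{\eps,0})$ is even. For $T=\eps^{-1}\cB_\eps$ the boundary condition is that of Atiyah, Patodi and Singer. Their index and signature theorems \cite[Theorems 3.10, 4.14]{APS}, with the Gauss--Bonnet theorem, give
\[
i(\eps^{-1}\cB_\eps)=-\tfrac12\big(\chi(X)+\sign(X)+\dim\ker\cB_\eps\big),\qquad\dim\ker\cB_\eps=1+b_1(M).
\]

Combining the four steps,
\[
\iota_{\rm an}\equiv\tfrac12\big(\chi(X)+\sign(X)+b_1(M)+1\big)+1\equiv\iota(\sH).\qedhere
\]
\end{proof}

\begin{remark}
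On the three-torus with $\theta=\cos z\,dx+\sin z\,dy$, take the orthonormal coframe $e^1=dz$, $e^2=-\sin z\,dx+\cos z\,dy$. The non-zero Fourier modes in $(x,y)$ contribute eigenvalues of even multiplicity. On the zero mode $S(f_1e^1+f_2e^2)=(f_2''+f_2)e^2$, which has exactly one positive eigenvalue. So $\iota_{\rm an}=1$, in agreement with the filling $X=T^2\times D^2$. For a Sasakian metric $A=0$, and $\iota_{\rm an}=0$.
\end{remark}

Finally we prove Corollary \ref{cor:Parity}. Its first statement is contained in Theorem \ref{thm:Main}(ii). For the second, let $X$ be any connected oriented four-manifold bounding $M$. Both $X$ and $X\#(\bbS^1\times\bbS^3)$ admit almost complex structures. Indeed they are spin$^c$, and the positive spinor bundle has a nowhere vanishing section because the boundary is non-empty. Their signatures agree and their Euler characteristics differ by two, so the induced plane fields on $M$ have different values of $\iota$. By the theorem of Lutz and Martinet \cite[\S4.3]{Geiges}, every cooriented plane field is homotopic to a positive contact structure. This gives the two required structures.

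\end{document}
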